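\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\allowdisplaybreaks[4]

\newcommand{\R}{\mathbb R}
\newcommand{\Sd}{\mathbb S^{d-1}}
\newcommand{\ii}{{\rm i}}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Resonances of a random potential]{A Weyl law for the scattering resonances of a random potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the scattering resonances of a Schr\"odinger operator with a compactly supported Gaussian random potential in any dimension $d\geq 2$. For almost every realization, the resonances near the real axis are shown to obey a Weyl law. The constant is the phase space volume of the line segments whose two endpoints lie in the support, which need not be convex or connected. In odd dimensions it follows that the conjectured lower bound $cr^d$ for the counting function holds almost surely after any bounded, compactly supported real potential is given an arbitrarily small smooth random perturbation. The proof combines the high frequency Born approximation, averaging over a frequency band, and a fractional moment estimate for the continued resolvent.
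\end{abstract}

\maketitle

\section{Introduction}

Scattering resonances play the role of eigenvalues in systems from which waves can escape. The real part of a resonance is a frequency of oscillation and its imaginary part is a rate of decay; see \cite{DZ,Z17} for the theory and its applications. The eigenvalues of a bounded body are counted by Weyl's law. Whether resonances obey a comparable law, and which volume should appear in it, is a long-standing question of scattering theory.

Let $V$ be a bounded, compactly supported potential in $\R^d$ with $d$ odd, and let $N_V(r)$ be the number of resonances of $-\Delta+V$ of modulus at most $r$. For $d=1$, Zworski \cite{Z87} proved that $N_V(r)\sim 2Lr/\pi$, where $L$ is the diameter of the support of $V$. Much less is known for $d\geq3$. The upper bound $N_V(r)=O(r^d)$ is proved in \cite{Z89a}, and its counterpart in even dimensions in \cite{V1,V2}. It is conjectured that $N_V(r)\geq cr^d$ for large $r$ whenever $V$ is real and nonzero (cf. \cite{Z17}). However, the general results give only infinitely many resonances under mild regularity \cite{SZ}, or $\limsup N_V(r)/r>0$ for smooth potentials \cite{SB}, and a complex potential may have no resonances at all \cite{C06}. Christiansen and Hislop \cite{CH05,CH10} showed that the order of growth of the counting function is generically equal to $d$. Asymptotic formulas are known for radial potentials which jump at the boundary of a ball \cite{Z89b,St}. They have been carried over, in various forms, to generic members of holomorphic families that are supported in this ball and contain such a potential \cite{C12,DN,DV}. The closest result to ours is due to Sj\"ostrand \cite{Sj14}. It concerns semiclassical operators whose potential is supported in a smooth strictly convex set and carries a small random perturbation depending on the semiclassical parameter $h$. With probability close to one, the resonances in a strip of width comparable to $h^{2/3}$ then follow the Weyl law of the Dirichlet problem, with an estimate of the remainder.

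A separate line of work studies the waves scattered by one fixed realization of a Gaussian potential. It was begun in \cite{LPS} and continued in \cite{CHL}. Li, Li and Wang \cite{LLW} treated elastic waves, and polyharmonic waves are considered in \cite{LLWY}. In these papers a quadratic expression in the data is averaged over a band of high frequencies. The limit is computed from the Born approximation and is almost surely independent of the realization. We follow \cite{LLW} in using a single realization and the high frequency Born approximation, here for the counting of resonances.

Specifically, let $d\geq2$ and consider the equation
\begin{equation}\label{a1}
-\Delta u+Vu-k^2u=0\quad\text{in }\R^d,\qquad V=V_0+\rho.
\end{equation}
Here $V_0$ is an arbitrary real, bounded and compactly supported function, and $\rho$ is a random field with covariance form $\langle\mathcal C_\rho\varphi,\varphi\rangle:=\mathbb E[\langle\rho,\varphi\rangle^2]$. We fix $\alpha\in[0,1/d)$ and put
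\[
\ell(t):=\log t\quad\text{if }\alpha=0,\qquad \ell(t):=t^\alpha\quad\text{if }\alpha>0.
\]

\begin{assumption}\label{as}
The set $\Omega\subset\R^d$ is nonempty, bounded and open, and $\rho$ is a real centered Gaussian field whose realizations are continuous and supported in $\overline\Omega$. For every compact $\Omega'\subset\Omega$ there is $C>1$ with the following property. For $x\in\Omega'$ and $0<s<1/C$ there is a continuous function $w=w_{x,s}$, supported in the ball $B(x,s)$, such that $0\le w\le1$, $\int w\geq s^d/C$, and
\begin{equation}\label{a2}
\langle w,\varphi\rangle^2\le e^{C\ell(1/s)}\langle\mathcal C_\rho\varphi,\varphi\rangle\quad\forall~\varphi\in C_0^\infty(\R^d;\R).
\end{equation}
\end{assumption}

Condition \eqref{a2} says that $\rho$ fluctuates in every small ball of $\Omega$. It holds with $\alpha=0$ for the standard microlocally isotropic fields of any order $-m$ with $m>d$, where $\Omega$ is the set on which the microlocal strength is positive. It holds with $\alpha=1/(2d)$ for certain fields with $C^\infty$ realizations. Both facts are checked in Lemma \ref{lem:ex}.

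The resolvent $(-\Delta+V-k^2)^{-1}$ continues meromorphically from $\im k>0$ across the positive real axis. Its poles are the resonances, and we write
\[
N(r,\eta):=\#\{\text{resonances }k:\ 1\le\re k\le r,\ -\eta\le\im k\le0\},
\]
counted with multiplicity. For a bounded set $E$ that is open or compact, define
\[
L_E(\omega,y):=\diam\big(E\cap(y+\R\omega)\big),\qquad
\cV(E):=\int_{\Sd}\int_{\omega^\perp}L_E(\omega,y)\,dy\,d\omega,
\]
where $\diam\emptyset=0$. Thus $\cV(E)$ is the measure of the set of pairs $(x,\omega)\in\R^d\times\Sd$ for which both half-lines $x\pm[0,\infty)\omega$ meet $E$. We have $\cV(E)\geq|\Sd||E|$, with equality when $E$ is convex. Our main result is the following.

\begin{theorem}\label{thm1}
Let $d\geq2$ and let $\rho$ satisfy Assumption \ref{as}. Almost surely, for every positive function $\eta(r)$ such that
\begin{equation}\label{a3}
\eta(r)/\ell(r^d)\to\infty,\qquad \eta(r)/r\to0\qquad\text{as }r\to\infty,
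\end{equation}
the resonances of $-\Delta+V_0+\rho$ satisfy
\begin{equation}\label{a4}
\frac{\cV(\Omega)}{d(2\pi)^d}\le\liminf_{r\to\infty}\frac{N(r,\eta(r))}{r^d}\le\limsup_{r\to\infty}\frac{N(r,\eta(r))}{r^d}\le\frac{\cV(\supp V)}{d(2\pi)^d}.
\end{equation}
If moreover $\Omega$ has a Lipschitz boundary and $\supp V_0\subset\overline\Omega$, then
\begin{equation}\label{a5}
N(r,\eta(r))=\frac{\cV(\Omega)}{d(2\pi)^d}\,r^d+o(r^d).
\end{equation}
\end{theorem}

In odd dimensions the resonances of a real potential are symmetric under $k\mapsto-\overline k$, and those counted by $N(r,\eta(r))$ have modulus at most $r+o(r)$. This gives the conjectured lower bound with probability one.

\begin{corollary}\label{cor}
Let $d\geq3$ be odd and let $\rho$ satisfy Assumption \ref{as}. For every real, bounded and compactly supported $V_0$, it holds almost surely that
\[
\liminf_{r\to\infty}\frac{N_{V_0+\rho}(r)}{r^d}\geq\frac{2\cV(\Omega)}{d(2\pi)^d}>0.
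\]
\end{corollary}

For convex $\Omega$, the constant in \eqref{a5} is that of the Dirichlet Laplacian in $\Omega$, so the resonances of a single realization determine the volume of $\Omega$. For other sets the constant also counts the segments that cross the gaps of $\Omega$. Formula \eqref{a5} is the one-dimensional law of \cite{Z87} integrated over all lines. When $\alpha=0$, the strip needs to be only slightly wider than logarithmic. Little more can be asked, since a region $\im k>-c\log|k|$ contains no large resonances (cf. \cite{DZ}).

To the best of our knowledge, \eqref{a5} is the first Weyl law for the resonances of a fixed potential in dimension $d\ge2$ that is not tied to a ball, and the bound $N_V(r)\geq cr^d$ was not previously known for typical potentials in $C_0^\infty$. We do not prove the conjecture for every individual potential, and we do not obtain asymptotics for the resonances far from the real axis.

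The Born series cannot be used in the region where the resonances lie. Let $H(k)$ be the difference between the outgoing and incoming resolvents of \eqref{a1}. For $\chi\in C_0^\infty(\Omega)$ with $0\le\chi\le1$, we define
\begin{equation}\label{a6}
\Psi(k):=\tfrac12\log\det\big(I+T(k)^*T(k)\big),\qquad T(k):=k\chi H(k)\chi,
\end{equation}
and average $\Psi(\lambda-\ii\eta)$ over a band $\lambda\in[ar,br]$. The proof has three steps.
\begin{enumerate}
\item For bounded $\eta$ the Born approximation is valid. It shows that the average grows with $\eta$ at a deterministic rate, of order $r^{d-1}$, which is governed by $\cV(\{\chi\ne0\})$.
\item At the depth $\eta=M\ell(r^d)$, the average is almost surely $O(r^{d-1}\ell(r^d))$, with a constant independent of $M$. So the growth must stop.
\item Up to a small error, the average is a convex function of $\eta$, except that its slope can drop by a controlled amount at each resonance. The first two steps therefore force a Weyl number of resonances.
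\end{enumerate}

The second step uses fractional moments in the spirit of \cite{AM}, together with the symmetry of the resolvent kernel. That this symmetry makes multiplicative random perturbations sufficient is an idea of Sj\"ostrand \cite{Sj09}; see also \cite{BS} for almost sure Weyl laws for the eigenvalues of non-self-adjoint operators. The estimation of determinants by singular values follows \cite{Z89a,DZ}.

Section 2 introduces a determinant whose zeros are the resonances and bounds its band averages. Section 3 carries out the three steps and proves the upper bound in \eqref{a4}, which holds for every bounded potential. Section 4 lists some remaining questions, and the appendix contains a technical growth estimate.

\section{The direct scattering problem}

We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of the frequency. The singular values of a compact operator $T$ are denoted by $\mu_1(T)\geq\mu_2(T)\geq\cdots$, its trace and Hilbert--Schmidt norms by $\|T\|_1$ and $\|T\|_2$, and its exterior powers by $\wedge^pT$. We use the standard identities (cf. \cite{Si})
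\begin{equation}\label{b0}
\|\wedge^pT\|=\prod_{j\le p}\mu_j(T),\qquad \det(I+T^*T)=\sum_{p\geq0}\|\wedge^pT\|_2^2.
\end{equation}

We first give examples of admissible fields. Let $\sigma\in C_0^\infty(\R^d)$ satisfy $0\le\sigma\le1$ and $\{\sigma>0\}=\Omega$. Let $\rho$ be the product of $\sigma$ and a real centered stationary Gaussian field with spectral density $S$, so that
\[
\langle\mathcal C_\rho\varphi,\varphi\rangle=(2\pi)^{-d}\int_{\R^d}S(\xi)|\widehat{\sigma\varphi}(\xi)|^2d\xi.
\]

\begin{lemma}\label{lem:ex}
\begin{itemize}
\item[(i)] If $S(\xi)=(1+|\xi|^2)^{-m/2}$ with $m>d$, then $\mathcal C_\rho$ has principal symbol $\sigma(x)^2|\xi|^{-m}$, and Assumption \ref{as} holds with $\alpha=0$.
\item[(ii)] If $S(\xi)=\exp(-|\xi|^{1/(2d+2)})$, then $\rho\in C_0^\infty(\R^d)$ almost surely, and Assumption \ref{as} holds with $\alpha=1/(2d)$.
\end{itemize}
\end{lemma}

\begin{proof}
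In case (i) we have $\mathcal C_\rho=\sigma(1-\Delta)^{-m/2}\sigma$. In both cases the regularity of the realizations follows from Kolmogorov's criterion. Choose a nonzero $b\in C_0^\infty(B(0,1))$ with $0\le b\le1$ and $|\hat b(\xi)|\lesssim e^{-|\xi|^{1/2}}$, and let $w=\sigma\, b((\cdot-x)/s)$. Since $\sigma$ is bounded below near $\Omega'$, we have $\int w\gtrsim s^d$. The Cauchy--Schwarz inequality gives
\[
\langle w,\varphi\rangle^2\lesssim\langle\mathcal C_\rho\varphi,\varphi\rangle\int_{\R^d}e^{-2|s\xi|^{1/2}}S(\xi)^{-1}d\xi.
\]
The integral is $O(s^{-m-d})$ in case (i). In case (ii) it is $O(\exp(Cs^{-1/(2d)}))$, because $|\xi|^{1/(2d+2)}\le s^{-1/(2d)}+|s\xi|^{1/2}$.
\end{proof}

Fix a ball $B=B(0,R)$ containing $\overline\Omega\cup\supp V_0$. Unless stated otherwise, operators act on $L^2(B)$. For $\re k>0$, let $R_\pm(k)$ be the holomorphic continuation of $1_B(-\Delta-k^2)^{-1}1_B$ from $\pm\im k>0$. These operators are compact and have symmetric kernels. The limiting absorption principle \cite{Ag} and Stone's formula (cf. \cite{DZ}) give
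\begin{equation}\label{b1}
\|R_\pm(k)\|\lesssim|k|^{-1}\quad(\pm\im k\geq0,\ \re k\geq1),\qquad R_+(k)-R_-(k)=\ii G(k),
\end{equation}
where $G(k)$ has the kernel
\[
G(k;x,y)=c_dk^{d-2}\int_{\Sd}e^{\ii k\omega\cdot(x-y)}d\omega,\qquad c_d:=\tfrac12(2\pi)^{1-d}.
\]

Write $k=\lambda-\ii\eta$. For a real cutoff $\chi\in C_0^\infty(\R^d)$, define $E_\pm:L^2(\Sd)\to L^2(\R^d)$ by
\[
(E_\pm f)(x):=\chi(x)\int_{\Sd}e^{\ii\lambda\omega\cdot x\pm\eta\omega\cdot x}f(\omega)d\omega.
\]
Then $\chi G\chi=c_dk^{d-2}E_+E_-^*$, and $Q_\pm:=c_d\lambda^{d-1}E_\pm^*E_\pm$ has the kernel
\begin{equation}\label{b2}
Q_\pm(\omega,\omega')=\frac12\Big(\frac\lambda{2\pi}\Big)^{d-1}\int_{\R^d}\chi(x)^2e^{-\ii\lambda(\omega-\omega')\cdot x\pm\eta(\omega+\omega')\cdot x}dx.
\end{equation}

\begin{lemma}\label{lem:G}
Let $\re k\geq1$. There are $C,c>0$ such that
\begin{equation}\label{b3}
\mu_j(G(k))\le\exp\big(C|k|-cj^{1/(d-1)}\big),\qquad j\geq1.
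\end{equation}
If $\im k$ stays in a bounded set, then $\|Q_\pm\|\lesssim1$ and
\begin{equation}\label{b4}
\|G(k)\|\lesssim|k|^{-1},\qquad\|G(k)\|_1\lesssim|k|^{d-2}.
\end{equation}
\end{lemma}

\begin{proof}
In the kernel of $G$, replace $e^{\ii k\omega\cdot x}$ by its Taylor polynomial of degree less than $n$. The error in this factor is at most $e^{-n+eR|k|}$. Polynomials of degree less than $n$ span a space of dimension $O(n^{d-1})$ on $\Sd$, so the new operator has rank $O(n^{d-1})$. This proves \eqref{b3}.

For bounded $\eta$, the kernel \eqref{b2} is $O(\lambda^{d-1}(1+\lambda|\omega-\omega'|)^{-n})$ for every $n$. Schur's test gives $\|Q_\pm\|\lesssim1$, that is, $\|E_\pm\|^2\lesssim\lambda^{1-d}$. Also $\|E_\pm\|_2\lesssim1$. Taking $\chi=1$ on $B$ yields \eqref{b4}.
\end{proof}

Fix $\Lambda\geq1$. In the rest of this section $V$ is any complex potential supported in $B$ with $\|V\|_\infty\le\Lambda+20$, and constants may depend on $\Lambda$. By \eqref{b1} and \eqref{b4}, there is $k_0\geq2$ such that $\|V\|_\infty\|R_-(k)\|\le\frac12$ in
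\[
\mathcal D:=\{k:\ \re k>k_0,\ \im k<2\}.
\]
In $\mathcal D$ the Lippmann--Schwinger operator factors as
\begin{equation}\label{b5}
I+VR_+=(I+VR_-)(I+A),\qquad A:=\ii(I+VR_-)^{-1}VG.
\end{equation}
Resonances are the points at which $I+VR_+(k)$ is not invertible, and their multiplicities are the Gohberg--Sigal multiplicities of this family (cf. \cite{DZ}). Hence the resonances in $\mathcal D$ are, with multiplicity, the zeros of
\[
F(k)=F(k,V):=\det(I+A).
\]
This function is holomorphic in $k$ and $V$. We denote its zeros by $k_j=\lambda_j-\ii\eta_j$.

After increasing $k_0$, we get from \eqref{b4} that $\|A\|\le\frac12$ for $|\im k|<2$. In this strip $F$ has no zeros, and $\log F:=\tr\log(I+A)$ satisfies
\begin{equation}\label{b6}
|\log F(k)|\le2\|A\|_1\lesssim|k|^{d-2}.
\end{equation}
By Cauchy's estimate, the same bound holds for $\partial_k\log F$ when $|\im k|\le1$ and $\re k>k_0+1$.

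By \eqref{b3}, there is $C_0$ such that $\log|F|\le\log\det(I+|A|)\le(C_0-1)|k|^d$ in $\mathcal D$. We measure the smallness of $F$ by
\[
Y(k)=Y(k,V):=C_0|k|^d-\log|F(k,V)|.
\]
Then $Y\geq|k|^d$ and $|\log|F||\lesssim Y$. If $F(k)\ne0$, we also have
\begin{equation}\label{b7}
\|\wedge^p(I+A)^{-1}\|\le\frac{\det(I+|A|)}{|\det(I+A)|}\le e^{Y},\qquad p\geq0.
\end{equation}
Indeed, in a space of finite dimension $n\geq p$, the number $|\det(I+A)|\,\|\wedge^p(I+A)^{-1}\|$ is the product of the $n-p$ largest singular values of $I+A$, and $\mu_j(I+A)\le1+\mu_j(A)$. The general case follows by approximation in the trace norm.

Although $Y$ is infinite at the resonances, its band averages are under control.

\begin{lemma}\label{lem:Y}
Let $0<a<b$. For large $r$ and all $0\le\eta\le r$,
\[
\frac1r\int_{ar}^{br}Y(\lambda-\ii\eta)\,d\lambda\lesssim r^d.
\]
\end{lemma}

\begin{proof}
Let $\vartheta:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. On the rectangle $ar/2<\re k<2br$, $|\im k|<2r$, put
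\[
u(k):=\vartheta(\im k)\log|F(k)|+Cr^{d-2}\sqrt{1+(\im k)^2}.
\]
By \eqref{b6}, the Laplacian of the first term is $O(r^{d-2})$ for $0\le\im k\le1$, and it is nonnegative elsewhere. So $u$ is subharmonic if $C$ is large.

The functions $r^{-d}u(r\,\cdot)$ are therefore subharmonic on a fixed rectangle, uniformly bounded above, and nonnegative at a fixed point of its upper half. Such a family is bounded in $L^1_{\rm loc}$ \cite[Theorem 4.1.9]{H}. By the Riesz decomposition, on a compact subset each member is the sum of a uniformly bounded harmonic function and the logarithmic potential of a measure of uniformly bounded mass. Its absolute value thus has uniformly bounded integrals over the segments in that subset. Since $u=\log|F|+O(r^{d-1})$ for $\im k\le0$, the lemma follows.
\end{proof}

The outgoing and incoming resolvents of \eqref{a1} are
\[
R_V^\pm:=R_\pm(I+VR_\pm)^{-1}=(I+R_\pm V)^{-1}R_\pm.
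\]
For $k\in\mathcal D$ with $F(k)\neq0$, it follows from \eqref{b1} and \eqref{b5} that
\begin{equation}\label{b8}
H:=R_V^+-R_V^-=\ii(I+R_-V)^{-1}G(I+A)^{-1}(I+VR_-)^{-1}.
\end{equation}
This operator is of trace class. Both $R_V^\pm$ are equal to their transposes and are right inverses of $-\Delta+V-k^2$ in $B$. Hence $H(x,y)=H(y,x)$, and $H$ solves \eqref{a1} in each variable. In particular,
\begin{equation}\label{b9}
\Delta_{x,y}H=\big(V(x)+V(y)-2k^2\big)H\quad\text{in }B\times B,
\end{equation}
so the kernel is of class $C^1$.

\section{The distribution of resonances}

Fix $\chi\in C_0^\infty(\Omega)$ with $0\le\chi\le1$, and let $T$ and $\Psi$ be given by \eqref{a6}. Thus $\Psi=\frac12\sum_j\log(1+\mu_j(T)^2)\geq0$. The following properties hold for every potential considered in Section 2.

\begin{lemma}\label{lem:Psi}
In $\mathcal D$ we have $\Psi\lesssim Y$ and, in the sense of distributions,
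\begin{equation}\label{c1}
\Delta\Psi\geq-2\pi\sum_j\delta_{k_j}.
\end{equation}
Away from the resonances,
\begin{equation}\label{c2}
\Psi\lesssim Y^{1-1/d}\log(2+\|T\|).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{b7} and \eqref{b8}, the inequality $\|\wedge^pT\|\le e^Y\|\wedge^p(4kG)\|$ holds in the operator norm and in the Hilbert--Schmidt norm. With \eqref{b0} and \eqref{b3} this gives $\Psi\le Y+C|k|^d$. So $\Psi\lesssim Y$, and $\Psi+\log|F|$ is locally bounded above.

Away from the resonances, $\Psi$ is the logarithm of the norm of $(\wedge^pT)_{p\geq0}$, which is a holomorphic function with values in a Hilbert space. Thus $\Psi+\log|F|$ is subharmonic there, and its isolated singularities are removable. This proves \eqref{c1}.

The bound in the operator norm gives
\[
p\log\mu_p(T)\le\log\|\wedge^pT\|\le Y+C|k|p-cp^{d/(d-1)}.
\]
Since $|k|\le Y^{1/d}$, we get $\mu_p(T)\le\exp(-\frac c2p^{1/(d-1)})$ for $p\geq C'Y^{1-1/d}$ with $C'$ large. These indices contribute $O(1)$ to $\Psi$, and each of the others contributes at most $\log(2+\|T\|)$.
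\end{proof}

\subsection{The Born approximation}

At a fixed distance from the real axis, the high frequency limit of $\Psi$ does not depend on the potential. For $\omega\in\Sd$ and $y\in\omega^\perp$, set
\[
q_\pm(\omega,y):=\frac12\int_\R\chi(y+t\omega)^2e^{\pm2\eta t}dt,\qquad
J(\eta):=\frac12\int_{\Sd}\int_{\omega^\perp}\log(1+q_+q_-)\,dy\,d\omega.
\]

\begin{theorem}\label{thm:born}
For every bounded $V$ supported in $B$ and every fixed $\eta\geq0$,
\begin{equation}\label{d1}
\lim_{\lambda\to\infty}\Big(\frac\lambda{2\pi}\Big)^{1-d}\Psi(\lambda-\ii\eta)=J(\eta).
\end{equation}
Moreover, $\liminf_{\eta\to\infty}J(\eta)/\eta\geq\cV(\{\chi\neq0\})$.
\end{theorem}

\begin{proof}
By \eqref{b1} and \eqref{b4}, the three inverses in \eqref{b8} are $I+O(\lambda^{-1})$. So $T_0:=\ii k\chi G\chi$ satisfies $\|T-T_0\|_1\lesssim\lambda^{d-2}$. The function $t\mapsto\log(1+t^2)$ is Lipschitz, and $\sum_j|\mu_j(T)-\mu_j(T_0)|\le\|T-T_0\|_1$. Hence we may replace $T$ by $T_0$ in \eqref{d1}. For $p\geq1$,
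\[
\tr(T_0^*T_0)^p=|k/\lambda|^{2p(d-1)}\tr(Q_+Q_-)^p.
\]

Write the last trace as the integral over $\omega_1,\dots,\omega_{2p}$ of the product of the kernels $Q_\pm(\omega_j,\omega_{j+1})$, with alternating signs and $\omega_{2p+1}=\omega_1=:\omega$. Substitute $\omega_j=\exp_\omega(v_j/\lambda)$, where $v_j\in\omega^\perp$, $|v_j|<\pi\lambda$ and $v_1=v_{2p+1}=0$. By \eqref{b2},
\[
(\lambda/2\pi)^{1-d}Q_\pm(\omega_j,\omega_{j+1})\to\hat q_\pm(\omega,v_j-v_{j+1}),
\]
where the hat denotes the Fourier transform on $\omega^\perp$. The rapid decay of the kernels justifies dominated convergence. The convolution of the $2p$ Fourier transforms, evaluated at zero, equals $(2\pi)^{(2p-1)(d-1)}\int_{\omega^\perp}(q_+q_-)^pdy$. Therefore
\[
(\lambda/2\pi)^{1-d}\tr(T_0^*T_0)^p\to\int_{\Sd}\int_{\omega^\perp}(q_+q_-)^p\,dy\,d\omega.
\]
The norms $\|T_0\|$ are bounded. Approximating $t^{-1}\log(1+t)$ uniformly by polynomials on a bounded interval, and using the case $p=1$ to control the error, we obtain \eqref{d1}.

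On a line that meets $\{\chi\ne0\}$, the quantity $(2\eta)^{-1}\log q_\pm$ tends to $\sup\{\pm t:\chi(y+t\omega)\ne0\}$ as $\eta\to\infty$. The sum of these two limits is $L_{\{\chi\neq0\}}(\omega,y)$. Fatou's lemma gives the last assertion.
\end{proof}

\subsection{The resolvent below the real axis}

This subsection is the only place where randomness is used. Its aim is the following estimate.

\begin{theorem}\label{thm:rand}
Let $V=V_0+\rho$, where $\rho$ satisfies Assumption \ref{as}, and let $0<a<b$. Almost surely there is a finite $C$ such that, for every $M\in\mathbb N$ and all sufficiently large integers $r$,
\[
\frac1r\int_{ar}^{br}\Psi\big(\lambda-\ii M\ell(r^d)\big)d\lambda\le Cr^{d-1}\ell(r^d).
\]
\end{theorem}

It suffices to work on each of the events $\mathcal A_\Lambda:=\{\|V\|_\infty\le\Lambda\}$, $\Lambda\in\mathbb N$. For $k\in\mathcal D$ and a bounded function $w$ supported in $B$, define
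\[
D_w:=\partial_t^2\log F(k,V+tw)\big|_{t=0},
\]
and put $D_w:=0$ if $F(k,V)=0$. We show first that $D_w$ is rarely large, and then that these derivatives control the kernel $H$.

\begin{lemma}\label{lem:frac}
Let $w\ne0$ be real, continuous and supported in $B$, with $|w|\le2$. Suppose that $\langle w,\varphi\rangle^2\le\kappa^2\langle\mathcal C_\rho\varphi,\varphi\rangle$ for some $\kappa\geq1$ and all real test functions $\varphi$. Then, uniformly in $k\in\mathcal D$ and $w$,
\[
\mathbb E\big[1_{\mathcal A_\Lambda}|D_w|^{1/4}Y^{-1}\big]\lesssim\kappa.
\]
\end{lemma}

\begin{proof}
By the Riesz representation theorem, the closed span of the variables $\langle\rho,\varphi\rangle$ contains a variable $X$ with $\mathbb E[X\langle\rho,\varphi\rangle]=\langle w,\varphi\rangle$ and $0<\mathbb EX^2\le\kappa^2$. Put $\xi:=X/\mathbb EX^2$ and $\rho':=\rho-\xi w$. These are jointly Gaussian and uncorrelated, hence independent. The variance of $\xi$ is at least $\kappa^{-2}$, so the suprema of its density over the intervals $[n,n+1]$, $n\in\mathbb Z$, have sum $O(\kappa)$.

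Fix $\rho'$ and $n$. Let $V_t:=V_0+\rho'+tw$, $f(t):=F(k,V_t)$, and $\mathcal I:=\{t\in[n,n+1]:\|V_t\|_\infty\le\Lambda\}$. It remains to prove that
\begin{equation}\label{e1}
\int_{\mathcal I}|(\log f)''(t)|^{1/4}\,Y(k,V_t)^{-1}dt\lesssim1.
\end{equation}
We may assume that $f$ does not vanish identically on $\mathcal I$. Let $t_0$ maximize $|f|$ on the compact set $\mathcal I$, and put $Y_0:=Y(k,V_{t_0})$. Then $Y(k,V_t)\geq Y_0>1$ on $\mathcal I$. In the disc $|t-t_0|\le8$ the function $f$ is holomorphic and $|f|< e^{Y_0}|f(t_0)|$.

By Jensen's formula, $f$ has $O(Y_0)$ zeros $t_i$ in $|t-t_0|\le4$. By Landau's lemma \cite[\S3.9]{T}, the holomorphic function $f'/f-\sum_i(t-t_i)^{-1}$ is $O(Y_0)$ in $|t-t_0|\le2$. Differentiating it, we find on $\mathcal I$ that
\[
|(\log f)''(t)|^{1/4}\lesssim Y_0^{1/4}+\sum_i|t-t_i|^{-1/2}.
\]
The integral of the right side over $\mathcal I$ is $O(Y_0)$, which proves \eqref{e1}.
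\end{proof}

Let $\Omega_\delta$ be the closed $\delta$-neighborhood of $\supp\chi$, and fix $\delta_0>0$ with $\Omega':=\Omega_{\delta_0}\subset\Omega$. For each sufficiently small dyadic number $s$, choose an $s$-net of $\Omega'$ with $O(s^{-d})$ points. Let $\mathcal W_s$ consist of the functions $w_{x,s}$ and $w_{x,s}+w_{y,s}$ from Assumption \ref{as}, with $x,y$ in this net. It has $O(s^{-2d})$ elements.

\begin{lemma}\label{lem:rec}
Let $\|V\|_\infty\le\Lambda$, $k\in\mathcal D$ and $F(k,V)\neq0$. There is a dyadic number $s$, comparable to $1/Y$, such that
\[
\|\chi H\chi\|\lesssim s^{-2d}\Big(1+\max_{w\in\mathcal W_s}|D_w|\Big).
\]
\end{lemma}

\begin{proof}
Differentiating $F=\det((I+VR_-)^{-1}(I+VR_+))$ in the direction $w$ gives $\partial_t\log F=\tr(wH)$. Since $\partial_tR_V^\pm=-R_V^\pm wR_V^\pm$, we get $D_w=-\tr(wHwH)-2\tr(wHwR_V^-)$. Polarization and the symmetry of $H$ yield
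\begin{equation}\label{e2}
\begin{aligned}
\iint w_1(x)w_2(y)H(x,y)^2dx\,dy={}&\tfrac12\big(D_{w_1}+D_{w_2}-D_{w_1+w_2}\big)\\
&-\tr(w_1Hw_2R_V^-)-\tr(w_2Hw_1R_V^-).
\end{aligned}
\end{equation}
We choose $w_1$ and $w_2$ so that there is no cancellation on the left.

By \eqref{b3}, \eqref{b7} and \eqref{b8}, $\|H\|_2\le e^{CY}$. The interior estimate for \eqref{b9} on balls of radius comparable to $1/|k|$ then gives $|H|\le e^n$ on $\Omega'\times\Omega'$, for an integer $n$ comparable to $Y$. Put $\delta:=\delta_0/n$, so that $\delta|k|\lesssim1$, and let
\[
m_j:=\max\{|H(x,y)|:\ x,y\in\Omega_{j\delta}\},\qquad0\le j\le n.
\]
We have $\|\chi H\chi\|\lesssim m_0$, so we may assume that $m_0>1$. Since $m_n\le e^n$, there is $j<n$ with $m_{j+1}\le em_j$. Let $m_j$ be attained at $(x_0,y_0)$. Then $|H|\le em_j$ on $B(x_0,\delta)\times B(y_0,\delta)$. By the interior gradient estimate for \eqref{b9}, there is a small dyadic $s\le\delta/4$, comparable to $\delta$, such that
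\[
|H(x,y)-H(x_0,y_0)|\le m_j/10\quad\text{on }B(x_0,2s)\times B(y_0,2s).
\]
Let $w_1$ and $w_2$ be the functions attached to points of the $s$-net within distance $s$ of $x_0$ and $y_0$, respectively. The left side of \eqref{e2} then has modulus at least $\frac12m_j^2\int w_1\int w_2\gtrsim s^{2d}m_j^2$.

To bound the traces in \eqref{e2}, consider the restriction to $B(x_0,\delta/2)$ of the $L^2$ solutions of \eqref{a1} in $B(x_0,\delta)$. After rescaling to the unit ball, the equation has uniformly bounded coefficients. The restriction is the product of $d+1$ restrictions between concentric balls. By Caccioppoli's inequality, each of these factors through the embedding of $H^1$ into $L^2$ on a ball, so its $i$th singular value is $O(i^{-1/d})$. The product therefore has trace norm $O(1)$. Since the range of $H$ consists of solutions,
\[
\|w_1Hw_2\|_1\lesssim\|1_{B(x_0,\delta)}Hw_2\|\lesssim m_j,
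\]
and the same holds for $w_2Hw_1$. As $\|R_V^-\|\lesssim1$, identity \eqref{e2} gives
\[
s^{2d}m_j^2\lesssim m_j+\max_{w\in\mathcal W_s}|D_w|.
\]
The lemma follows because $m_j\geq m_0>1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rand}]
Define
\[
Z(k):=1_{\mathcal A_\Lambda}\sum_se^{-C_1\ell(1/s)}\sum_{w\in\mathcal W_s}|D_w|^{1/4}Y^{-1},
\]
where $s$ runs over the small dyadic numbers. Since $\ell(t)\gtrsim\log t$, it follows from \eqref{a2} and Lemma \ref{lem:frac} that $\mathbb EZ(k)\lesssim1$ in $\mathcal D$ when $C_1$ is large. On $\mathcal A_\Lambda$ we have $|D_w|\le(ZYe^{C_1\ell(1/s)})^4$ for $w\in\mathcal W_s$. Lemma \ref{lem:rec} and $|k|^d\le Y$ therefore give
\begin{equation}\label{e3}
\log(2+\|T\|)\lesssim\ell(Y)+\log(1+Z)
\end{equation}
away from the resonances.

Let $[g]_r$ denote the mean value of $g(\lambda-\ii M\ell(r^d))$ over $\lambda\in[ar,br]$. Markov's inequality gives $\mathbb P([Z]_r>r^2)\lesssim r^{-2}$. By the Borel--Cantelli lemma, almost surely $[Z]_r\le r^2$ for each $M\in\mathbb N$ and all large integers $r$. Since $\alpha d<1$, we have $M\ell(r^d)\le r$ for large $r$, and Lemma \ref{lem:Y} gives $[Y]_r\lesssim r^d$. By \eqref{c2}, \eqref{e3} and H\"older's inequality,
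\[
[\Psi]_r\lesssim[Y]_r^{1-1/d}\Big([\ell(Y)^d]_r^{1/d}+[\log^d(1+Z)]_r^{1/d}\Big).
\]
The functions $t^{\alpha d}$ and $\log^d(e^d+t)$ are concave on $[0,\infty)$. Jensen's inequality bounds the right side by $Cr^{d-1}\ell(r^d)$, with $C$ independent of $M$.
\end{proof}

\subsection{The counting function}

The upper bound in \eqref{a4} is deterministic.

\begin{theorem}\label{thm:up}
Let $V$ be real, bounded and supported in a compact set $K\subset B$. If $\eta(r)=o(r)$, then
\[
\limsup_{r\to\infty}\frac{N(r,\eta(r))}{r^d}\le\frac{\cV(K)}{d(2\pi)^d}.
\]
\end{theorem}

It rests on the next estimate, which is proved in the appendix.

\begin{lemma}\label{lem:growth}
Let $V$ and $K$ be as in Theorem \ref{thm:up}. For every $\varepsilon>0$ there are $\theta_0,C>0$ such that, for large $\lambda$ and $0\le\eta\le\theta_0\lambda$,
\[
\log|F(\lambda-\ii\eta)|\le(\cV(K)+\varepsilon)\,\eta\Big(\frac\lambda{2\pi}\Big)^{d-1}+C\lambda^{d-1}\log\lambda.
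\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:up}]
Let $0\le\psi\in C_0^\infty((0,\infty))$ and
\[
g(\eta):=\int\psi(\lambda/r)\log|F(\lambda-\ii\eta)|\,d\lambda.
\]
Since $\Delta\log|F|=2\pi\sum_j\delta_{k_j}$, we have in the sense of distributions
\[
g''=2\pi\sum_j\psi(\lambda_j/r)\delta_{\eta_j}-r^{-2}\int\psi''(\lambda/r)\log|F(\lambda-\ii\eta)|\,d\lambda.
\]
The last term is $O(r^{d-1})$ for $0\le\eta\le r$ by Lemma \ref{lem:Y}. By \eqref{b6}, $g(0)$ and $g'(0)$ are also $O(r^{d-1})$. Integrating twice, we get for $0<\theta<1$ that
\[
2\pi\sum_j\psi(\lambda_j/r)(\theta r-\eta_j)_+\le g(\theta r)+C(\theta^2r^{d+1}+r^d),
\]
with $C$ independent of $\theta$. For small $\theta$, Lemma \ref{lem:growth} applies to $g(\theta r)$. Dividing by $2\pi\theta r^{d+1}$ gives
\[
\limsup_{r\to\infty}r^{-d}\sum_{\eta_j\le\eta(r)}\psi(\lambda_j/r)\le\frac{\cV(K)+\varepsilon}{(2\pi)^d}\int\psi(t)t^{d-1}dt+C\theta.
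\]
Let $\theta\to0$, then $\varepsilon\to0$, and then let $\psi$ decrease to the indicator function of $[a,1]$, where $0<a<1$.

The remaining resonances counted by $N(r,\eta(r))$ lie in the fourth quadrant and have modulus at most $2ar$ for large $r$. The number of resonances in this quadrant with modulus at most $t$ is $O(t^d)$ as $t\to\infty$ \cite{Z89a,V1,V2}. Letting $a\to0$ completes the proof.
\end{proof}

It remains to combine the preceding estimates.

\begin{proof}[Proof of Theorem \ref{thm1}]
The last inequality in \eqref{a4} is Theorem \ref{thm:up}. To prove the first, fix $\chi$ as above, $\psi\in C_0^\infty((0,1))$ with $0\le\psi\le1$, $M\in\mathbb N$ and $h_0>0$. For large integers $r$, put $h_r:=M\ell(r^d)$ and
\[
f(\eta):=\int\psi(\lambda/r)\Psi(\lambda-\ii\eta)\,d\lambda,\qquad0\le\eta\le h_r.
\]
This function is nonnegative. It is continuous, because $\Psi$ is continuous away from the resonances and has at most logarithmic singularities at them. By Lemmas \ref{lem:Psi} and \ref{lem:Y}, on $(0,h_r)$ we have
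\[
f''\geq-\nu,\qquad\nu:=2\pi\sum_{\eta_j<h_r}\psi(\lambda_j/r)\delta_{\eta_j}+Cr^{d-1}d\eta.
\]
Thus $f(\eta)+\int_0^{h_r}(\eta-t)_+d\nu(t)$ is convex. The slopes of the added term lie between $0$ and the total mass of $\nu$. Comparing the slopes of the chords over $[0,h_0]$ and $[h_0,h_r]$, we obtain
\begin{equation}\label{f1}
2\pi N(r,h_r)+Ch_rr^{d-1}\geq\frac{f(h_0)-f(0)}{h_0}-\frac{f(h_r)}{h_r-h_0}.
\end{equation}

Theorem \ref{thm:born} gives
\[
f(h_0)-f(0)=\frac{J(h_0)-J(0)}{(2\pi)^{d-1}}\,r^d\int\psi(t)t^{d-1}dt+o(r^d).
\]
By Theorem \ref{thm:rand}, the last quotient in \eqref{f1} is almost surely at most $Cr^d/M$ for large $r$, with $C$ independent of $M$. Also $h_r=o(r)$. If $\eta(r)$ satisfies \eqref{a3}, then $N(r,\eta(r))\geq N(\lfloor r\rfloor,h_{\lfloor r\rfloor})$ for all large real $r$. Hence
\[
\liminf_{r\to\infty}\frac{N(r,\eta(r))}{r^d}\geq\frac{J(h_0)-J(0)}{(2\pi)^dh_0}\int\psi(t)t^{d-1}dt-\frac CM.
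\]
Let $M\to\infty$ and then $h_0\to\infty$, using the last assertion of Theorem \ref{thm:born}. Finally let $\psi$ increase to $1$ on $(0,1)$ and let $\{\chi\neq0\}$ increase to $\Omega$, both along sequences. Monotone convergence gives the first inequality in \eqref{a4}. Only countably many null sets have been discarded, and none of them depends on the function $\eta(r)$.

For \eqref{a5} it remains to check that $\cV(\overline\Omega)=\cV(\Omega)$ when $\partial\Omega$ is Lipschitz. Fix $\omega$ and project $\partial\Omega$ onto $\omega^\perp$. By Rademacher's theorem and the area formula, almost every line of direction $\omega$ meets $\partial\Omega$ only at points where a tangent plane exists and is transversal to $\omega$. Each such point is a limit of points of $\Omega$ on the same line. Thus $L_{\overline\Omega}=L_\Omega$ almost everywhere.
\end{proof}

\section{Conclusion}

We have shown that the density of resonances near the real axis is a statistically stable quantity for the Gaussian potentials of Assumption \ref{as}. When the deterministic part is supported in the Lipschitz region where the field fluctuates, this density depends on that region alone. It is also the largest density that any bounded real potential supported there can have. The Born approximation supplies its value, while randomness is needed only to stop the growth of the continued resolvent.

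Several questions remain. Inequality \eqref{f1} is deterministic, so the conjectured lower bound holds for any potential for which the average $f(h_r)$ is $o(h_rr^d)$ along some depths $h_r\to\infty$ with $h_r=o(r)$. We do not know whether every nonzero real potential has this property for some nonzero cutoff $\chi$. Our argument gives no remainder estimate in \eqref{a5}, and it does not count the resonances at a positive angle from the real axis. Distributional potentials of order $-m$ with $m\le d$, and elastic waves with their two speeds, also require further work.

\appendix

\section{Proof of Lemma \ref{lem:growth}}

We split $G$ into operators of rank one, each concentrated near a line, and apply the inequality
\begin{equation}\label{g1}
\det(I+|S_1+S_2|)\le\det(I+|S_1|)\det(I+|S_2|),
\end{equation}
which holds for all trace class operators \cite{SS}. Let $K_\delta$ be the closed $\delta$-neighborhood of $K$. Fix $\delta\in(0,1)$ and put $a:=c_0\delta$, where $c_0>0$ is a small constant depending only on $d$ and $R$.

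By a cap we mean a set of directions
\[
\omega(\xi)=\xi+\sqrt{1-|\xi|^2}\,\omega_\nu,\qquad\xi\in P_\nu,
\]
where $\omega_\nu\in\Sd$ and $P_\nu\subset\omega_\nu^\perp$ is an open cube centered at $0$ of diameter at most $a$. The area of the cap is at least $|P_\nu|$. By Vitali's covering theorem and compactness, $\Sd$ is covered by finitely many caps of total area at most $|\Sd|+\delta$.

For each $n\in\mathbb N$ we choose a partition of unity subordinate to this cover, and multiply its $\nu$th member by the Jacobian $(1-|\xi|^2)^{-1/2}$ to obtain $\beta^+_\nu\in C_0^\infty(P_\nu)$. We also choose $\beta_\nu^-\in C_0^\infty(P_\nu)$ equal to $1$ on $\supp\beta_\nu^+$. This can be done so that
\begin{equation}\label{g2}
|\partial^\gamma\beta_\nu^\pm|\le C_2(C_2n)^{|\gamma|},\qquad|\gamma|\le n,
\end{equation}
with $C_2$ independent of $n$. These are Ehrenpreis cutoffs: one convolves fixed cutoffs in $\R^d$ with $n$ mollifiers of width $c/n$, and the bounds are preserved under analytic substitutions and multiplication by analytic functions \cite[Sections 1.4 and 8.4]{H}. We take $n=\lfloor c_1\lambda\rfloor$, with $c_1>0$ so small that $n\le a^2\lambda$ and $C_2n\le a\lambda$.

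Let $\Gamma_\nu\subset\omega_\nu^\perp$ be the lattice for which the functions $e^{\ii\lambda\xi\cdot y}$, $y\in\Gamma_\nu$, form the Fourier basis of $L^2(P_\nu)$. It has $|P_\nu|(\lambda/2\pi)^{d-1}$ points per unit volume. Parseval's identity gives
\begin{equation}\label{g3}
G(k;x,x')=c_dk^{d-2}\sum_\nu|P_\nu|^{-1}\sum_{y\in\Gamma_\nu}p^+_{\nu,y}(x)p^-_{\nu,y}(x'),
\end{equation}
where
\[
p^\pm_{\nu,y}(x):=\int_{P_\nu}\beta^\pm_\nu(\xi)e^{\pm\ii(k\omega(\xi)\cdot x-\lambda\xi\cdot y)}d\xi.
\]
In what follows, $C$ depends only on $d$ and $R$, while the constants implied by $\lesssim$ and $O(\cdot)$ may depend on the cover. For $x\in B$ we have the immediate bound
\begin{equation}\label{g4}
|p^\pm_{\nu,y}(x)|\lesssim\exp(\pm\eta\,\omega_\nu\cdot x+Ca\eta).
\end{equation}

Next write $x=x_\perp+t\omega_\nu$ with $x_\perp\in\omega_\nu^\perp$. The integrand of $p^\pm_{\nu,y}(x)$ is $e^{\pm\ii\lambda\xi\cdot(x_\perp-y)}\beta_\nu^\pm\Phi$, where
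\[
\Phi(\xi):=\exp\big(\pm\ii\lambda t\sqrt{1-\xi\cdot\xi}\pm\eta\,\omega(\xi)\cdot x\big).
\]
If one coordinate of $\xi\in P_\nu$ is shifted by $\zeta\in\mathbb C$ with $|\zeta|\le a$, then $|\Phi|\le\exp(C\eta+Ca\lambda|\zeta|)$. Cauchy's estimate on the circle $|\zeta|=n/(a\lambda)$ gives
\[
|\partial_{\xi_i}^l\Phi|\le(a\lambda)^le^{C\eta+Cn},\qquad l\le n.
\]
Together with \eqref{g2}, this yields $|\partial_{\xi_i}^n(\beta_\nu^\pm\Phi)|\lesssim(2a\lambda)^ne^{C\eta+Cn}$. We integrate by parts $n$ times in the coordinate in which $x_\perp-y$ is largest. If $c_0$ is small, we obtain
\begin{equation}\label{g5}
|p^\pm_{\nu,y}(x)|\lesssim e^{C\eta}\Big(\frac{Ca}{|x_\perp-y|}\Big)^n\le e^{C\eta-n}\Big(\frac\delta{|x_\perp-y|}\Big)^n.
\end{equation}

Let $x,x'\in K$. If both points are within distance $\delta$ of the line $y+\R\omega_\nu$, their projections onto this line belong to $K_\delta$, and so $\omega_\nu\cdot(x-x')\le L_{K_\delta}(\omega_\nu,y)$. Otherwise \eqref{g4} and \eqref{g5} give $|p^+_{\nu,y}(x)p^-_{\nu,y}(x')|\lesssim e^{-n/2}$, provided that $\eta\le\theta_0\lambda$ with $\theta_0$ small. In both cases
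\begin{equation}\label{g6}
|p^+_{\nu,y}(x)p^-_{\nu,y}(x')|\lesssim\exp\big(\eta L_{K_\delta}(\omega_\nu,y)+Ca\eta\big).
\end{equation}
By \eqref{g5}, the terms of \eqref{g3} with $|y|>2R+2$ have trace norms whose sum is $O(1)$.

The operator $\mathcal B:=\ii(I+VR_-)^{-1}V$ is uniformly bounded and satisfies $\mathcal B=1_K\mathcal B1_K$. Hence $F=\det(I+\mathcal B1_KG1_K)$. Applying \eqref{g1} to the decomposition \eqref{g3} and using \eqref{g6}, we get
\begin{equation}\label{g7}
\log|F|\le\eta\sum_\nu\sum_{\substack{y\in\Gamma_\nu\\|y|\le2R+2}}\big(L_{K_\delta}(\omega_\nu,y)+Ca\big)+O(\lambda^{d-1}\log\lambda).
\end{equation}
For large $\lambda$ the cells of $\Gamma_\nu$ have diameter less than $\delta$. The inner sum is then at most
\[
|P_\nu|\Big(\frac\lambda{2\pi}\Big)^{d-1}\Big(\int_{\omega_\nu^\perp}L_{K_{2\delta}}(\omega_\nu,y)\,dy+Ca\Big).
\]
For any $\omega$ in the $\nu$th cap, a rotation through an angle $O(a)$ takes $\omega_\nu$ to $\omega$ and maps $K_{2\delta}$ into $K_{3\delta}$. The last integral is therefore at most $\int_{\omega^\perp}L_{K_{3\delta}}(\omega,y)dy$. Since the caps cover $\Sd$ and have total area at most $|\Sd|+\delta$, the double sum in \eqref{g7} is at most
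\[
\Big(\frac\lambda{2\pi}\Big)^{d-1}\big(\cV(K_{3\delta})+C\delta\big).
\]
Because $K$ is compact, $L_{K_{3\delta}}$ decreases pointwise to $L_K$ as $\delta\to0$. So $\cV(K_{3\delta})+C\delta\le\cV(K)+\varepsilon$ for small $\delta$, and the lemma is proved. \qed

\end{document}
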